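\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbf G}
\newcommand{\jj}{\mathbf j}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ecr}{E_{\mathrm{cr}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\SAT}{SAT}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\Sur}{Sur}
\allowdisplaybreaks

\title[$3$-colorability of random triangle-free graphs]{The limiting probability that a random triangle-free graph is $3$-colorable}
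\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limiting distribution of the chromatic number of a random triangle-free graph inside the scaling window of the transition from $\chi=3$ to $\chi=4$, whose width was found by Mizgerd, Perkins, and Wang. The limit is given by an explicit integral of Airy functions.

The main step is to find the limiting probability of satisfiability of random $2$-SAT inside its scaling window. We do this for both the bipartite and the standard model, and the two limits agree. The formula confirms the prediction of Dovgal, de Panafieu, and Ravelomanana that the limit for the standard model can be expressed through Airy functions.
\end{abstract}

\maketitle

\section{Introduction}

A transition in the evolution of a random graph can be described at three levels of precision. One first locates the threshold, then finds the width of the scaling window, and finally computes the limiting probability at each point of the window. For connectivity of $G(n,p)$, for example, the threshold is $\log n/n$, the width is $\Theta(1/n)$, and the limit at $p=(\log n+c)/n$ is $\exp(-e^{-c})$. There the last step reduces to a Poisson count of small obstructions. It is usually much harder when the obstructions are large.

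This paper carries out the last step for $3$-colorability of random triangle-free graphs. We consider a uniform sample from the set $\mathcal T(n,m)$ of triangle-free graphs on $[n]$ with $m$ edges, and also $G(n,p)$ conditioned to have no triangle. We write `whp' for `with probability $1-o(1)$'.

Almost all triangle-free graphs are bipartite~\cite{EKR}. Osthus, Pr\"omel, and Taraz~\cite{OPT} showed that this persists in $\mathcal T(n,m)$ down to $m\sim\frac{\sqrt3}4n^{3/2}\sqrt{\log n}$, and Pr\"omel and Taraz~\cite{PT} asked for the chromatic number below that point. Jenssen, Perkins, and Potukuchi~\cite{JPP} proved that $3$-colorability is lost at $m\sim\frac{\sqrt2}4n^{3/2}\sqrt{\log n}$ and $4$-colorability at $m\sim\frac14n^{3/2}\sqrt{\log n}$. Mizgerd, Perkins, and Wang~\cite{MPW} then found the widths of both scaling windows. Let $\psi=\psi(n)>1$ solve $\psi e^{-\psi}=2/n$, and put
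\[ m_c:=n^{3/2}\sqrt{\psi/8},\qquad p_c:=\sqrt{2\psi/n}. \]

\begin{theorem}[\cite{MPW}]\label{thm:MPW}
Let $\G$ be uniform in $\mathcal T(n,m)$, where $m=m_c+\omega n^{4/3}(\log n)^{-1/3}$ and $|\omega|\ll n^{1/6}(\log n)^{5/6}$. Then whp $\chi(\G)=3$ if $\omega\to\infty$, and whp $\chi(\G)=4$ if $\omega\to-\infty$. For constant $\omega$, both values have probability bounded away from $0$.
\end{theorem}

They also computed the limiting probability in the window for $4$-colorability. For $3$-colorability they left this open, because it depends on the corresponding open problem for random $2$-SAT.

Our main result gives this limit. Let $\Ai$ and $\Bi$ be the Airy functions. For $\Re t>0$ and $\mu\in\mathbb R$ define
\begin{align}
\Lambda(t)&:=\frac1{2\pi}\int_{-\infty}^\infty\frac{e^{tx}\,dx}{\Bi(x)-i\Ai(x)},\notag\\
\Phi(\mu)&:=\frac{e^{-\mu^3/6}}{\sqrt\pi}\lim_{R\to\infty}\Im\int_R^{R+i\infty}e^{(\mu-t)^3/24}\sqrt{\Lambda(t)}\,dt.\label{eq:airy}
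\end{align}
The square root is the continuous branch with positive real part at $t=R$. Theorem~\ref{thm:Phi} below shows that $\Phi$ is well defined and decreases from $1$ to $0$.

\begin{theorem}\label{thm:m}
Fix $\eps>0$ and suppose $\frac{1+\eps}4n^{3/2}\sqrt{\log n}\le m\le\frac12n^{3/2}\sqrt{\log n}$. Write $m=m_c+\omega n^{4/3}(\log n)^{-1/3}$, and let $\G$ be uniform in $\mathcal T(n,m)$. Then $\chi(\G)\le4$ whp and
\[ \Pr[\chi(\G)\le3]=\Phi(-2^{7/3}\omega)+o(1). \]
For constant $\omega$, the probabilities of $\chi(\G)=3$ and $\chi(\G)=4$ tend to $\Phi(-2^{7/3}\omega)$ and $1-\Phi(-2^{7/3}\omega)$.
\end{theorem}

For larger $m$ the graph is bipartite whp~\cite{OPT}. The same function governs the binomial model.

\begin{theorem}\label{thm:p}
Fix $\eps>0$ and suppose $(1+\eps)\sqrt{\log n/n}\le p\le2\sqrt{\log n/n}$. Write $p=p_c+\omega n^{-2/3}(\log n)^{-1/3}$, and let $\G$ be $G(n,p)$ conditioned to be triangle-free. Then $\chi(\G)\le4$ whp and
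\[ \Pr[\chi(\G)\le3]=\Phi(-2^{1/3}\omega)+o(1). \]
For constant $\omega$, the probabilities of $\chi(\G)=3$ and $\chi(\G)=4$ tend to $\Phi(-2^{1/3}\omega)$ and $1-\Phi(-2^{1/3}\omega)$.
\end{theorem}

\subsection{From \texorpdfstring{$3$}{3}-colorability to \texorpdfstring{$2$}{2}-SAT}
Inside the window, $\G$ whp consists of a bipartite graph together with a small matching of `defect edges' in each part~\cite{JPP}. As shown in~\cite{MPW}, a $3$-coloring then amounts to choosing one endpoint of each defect edge so that the chosen vertices are independent. This is a $2$-SAT instance in which every clause joins the two parts.

We follow this reduction and include a short proof of it, which treats both models and the whole range of Theorems~\ref{thm:m} and~\ref{thm:p} at once. The new content of the paper is the analysis of the random formula.

\subsection{Standard and bipartite \texorpdfstring{$2$}{2}-SAT}
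For $\tau\in\{1,2\}$, take $\tau$ classes of $N$ variables each. Call a pair of distinct variables \emph{admissible} if $\tau=1$, or if $\tau=2$ and they lie in different classes. The formula $F^{(\tau)}_{N,q}$ contains each of the four clauses on each admissible pair independently with probability $q$. Thus $\tau=1$ is the standard model and $\tau=2$ is the bipartite one.

Write $2Nq=1+\mu(\tau N)^{-1/3}$. Bollob\'as, Borgs, Chayes, Kim, and Wilson~\cite{BBCKW} showed for $\tau=1$ and $1\ll|\mu|\ll N^{1/3}$ that the probability of satisfiability is $1-\Theta(|\mu|^{-3})$ if $\mu<0$ and $\exp(-\Theta(\mu^3))$ if $\mu>0$. The same bounds for $\tau=2$ are proved in~\cite{MPW}. For $\tau=1$, Kim~\cite{Kim} identified the subcritical constant as $1/16$, and Dovgal~\cite{Dov} refined the subcritical picture. Dovgal, de Panafieu, and Ravelomanana~\cite{DPR} enumerated satisfiable formulas exactly. They predicted that the limit in the window has an expression in terms of Airy functions, and obtained the value $0.90622396067$ at $\mu=0$ by non-rigorous numerical extrapolation. To our knowledge, even the existence of the limit had not been proved.

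\begin{theorem}\label{thm:SAT}
Fix $\tau\in\{1,2\}$ and $\mu\in\mathbb R$. If $2Nq=1+(\mu+o(1))(\tau N)^{-1/3}$, then
\[ \lim_{N\to\infty}\Pr[\SAT(F^{(\tau)}_{N,q})]=\Phi(\mu). \]
\end{theorem}

The proof produces $\Phi$ as a series. Give a multidigraph $D$ with arc multiplicities $m_{vv'}$ the weight $\wt(D):=1/\prod m_{vv'}!$, and call it \emph{cubic} if every vertex has total degree $3$. Let $(2r)!\,s_r$ be the total weight of the strongly connected cubic multidigraphs on $[2r]$. Define $c_r$ by
\begin{equation}\label{eq:c}
\sum_{r\ge0}c_ry^r=\exp\Big\{-\frac12\sum_{r\ge1}s_ry^r\Big\}=1-\frac y4-\frac{33y^2}{32}-\frac{1433y^3}{128}-\cdots.
\end{equation}
These coefficients can be computed from~\eqref{eq:Zq} and~\eqref{eq:Zminus}. Put
\[ u(t):=\frac{(t-\mu)(t+\mu)^2}8,\qquad I_r(\mu):=\frac1{2\pi i}\int e^{u(t)}t^{1/2-3r}\,dt. \]
Here and below, an integral in $t$ without limits runs upward along any vertical line with $\Re t>|\mu|$.

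\begin{theorem}\label{thm:Phi}
The limit in~\eqref{eq:airy} exists, and
\begin{equation}\label{eq:series}
\Phi(\mu)=\sqrt\pi\sum_{r\ge0}c_r2^{-r}I_r(\mu).
\end{equation}
The function $\Phi$ is real-analytic and strictly decreasing, and
\[ \Phi(\mu)=\begin{cases}1-\frac1{16}|\mu|^{-3}+O(\mu^{-6})&\mu\to-\infty,\\[2pt] \big(\frac1{\sqrt3}+O(\mu^{-3})\big)\,e^{-4\mu^3/27}&\mu\to+\infty.\end{cases} \]
\end{theorem}

The first asymptotic matches Kim's constant. At the center of the window, Hankel's integral for $1/\Gamma$ gives
\[ \Phi(0)=\frac{2\sqrt2}3\sum_{r\ge0}\frac{c_r}{8^r(2r-1)!!}. \]
The terms with $r\le8$ sum to about $0.90623$, in line with the prediction of~\cite{DPR}.

The proof of Theorem~\ref{thm:SAT} starts by writing the indicator of satisfiability as a signed count of `cubes' of solutions. Its expectation is a sum over digraphs with a factor $-1/2$ for each strong component. For $\tau=1$ this is a variant of the formula of~\cite{DPR}, where the same factor appears. We sum over the one-vertex components by a Gaussian integral, as in~\cite{FSS,DPRRW}, and sort the other components by their kernels, as in~\cite{Wri,JKLP}. The difficulty is that $c_r$ can be bounded only factorially and the terms have both signs. We overcome it with explicit bounds, valid for digraphs of every size, which show that the expansion converges geometrically and uniformly in $N$.

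\subsection{Outline of paper}
Section~\ref{sec:prelim} recalls the structure of random triangle-free graphs, and Section~\ref{sec:structure} describes their defect edges and $3$-colorings. Section~\ref{sec:reduction} deduces Theorems~\ref{thm:m} and~\ref{thm:p} from Theorems~\ref{thm:SAT} and~\ref{thm:Phi}. Sections~\ref{sec:exact} and~\ref{sec:window} show that the probability of satisfiability converges to the series~\eqref{eq:series}. Section~\ref{sec:Phi} proves Theorem~\ref{thm:Phi}, with one computation left to Appendix~\ref{app}.

\section{Preliminaries for triangle-free graphs}\label{sec:prelim}

In the setting of Theorem~\ref{thm:p}, let $\lambda=p/(1-p)$. In the setting of Theorem~\ref{thm:m}, let $\lambda_0=4m/n^2$ and $\lambda=\lambda_0+\lambda_0^2+(\lambda_0^2n-1)\lambda_0e^{-\lambda_0^2n/2}$. In both cases define $q_0$ by $q_0/(1-q_0)=\lambda e^{-\lambda^2n/2}$. For graphs $(A,S)$ and $(B,T)$, let $S\,\square\,T$ be their Cartesian product, a graph on $A\times B$.

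\begin{theorem}[{\cite[Theorems 1.7 and 2.1]{JPP}}]\label{thm:JPP}
In either setting, the law of $\G$ is within total variation distance $o(1)$ of that of the following graph.
\begin{enumerate}
\item Choose $\zeta\in\mathbb Z$ with probability proportional to $(1+\lambda)^{-\zeta^2}$, and a uniform partition $(A,B)$ of $[n]$ with $|A|=\lfloor n/2\rfloor+\zeta$.
\item Choose defect edges $S\sim G(A,q_0)$ and $T\sim G(B,q_0)$ independently.
\item Choose an independent set $\Ecr$ of $S\,\square\,T$. In the binomial model its probability is proportional to $\lambda^{|\Ecr|}$. In $\mathcal T(n,m)$ it is uniform among those of size $m-|S|-|T|$.
\item Output $S\cup T\cup\Ecr$. (The output is arbitrary if a step is impossible or $S\cup T$ has a triangle.)
\end{enumerate}
\end{theorem}

By passing to subsequences, we may work in the following setting until the end of Section~\ref{sec:reduction}.

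\begin{assumption}\label{ass}
The graph $\G$ is generated as in Theorem~\ref{thm:JPP}. The number $\mu_n$, equal to $-2^{7/3}\omega$ for $\mathcal T(n,m)$ and to $-2^{1/3}\omega$ for the binomial model, tends to some $\mu\in[-\infty,\infty]$.
\end{assumption}

We have $\lambda=\Theta(\sqrt{\log n/n})$ and $nq_0=o(1)$. Since $\lambda$ differs from $p$, or from $4m/n^2$, by $O(\log n/n)$,
\begin{equation}\label{eq:lambda}
\lambda=p_c-(2^{-1/3}\mu_n+o(1))\,n^{-2/3}(\log n)^{-1/3}.
\end{equation}
Call $(A,B,S,T)$ \emph{typical} if $\big||A|-n/2\big|\le n^{1/3}$ and each of $\G[A]$, $\G[B]$ is a forest with maximum degree at most $\log n$ and at least $n/3$ isolated vertices. This holds whp. Indeed, $\E\zeta^2=O(1/\lambda)$, and the other conditions follow from $nq_0=o(1)$ by first moment bounds.

The next lemma is all that we use about the crossing edges.

\begin{lemma}\label{lem:expose}
Fix a typical $(A,B,S,T)$. Let $W\subset A\times B$ with $|W|\le n^{5/4}$, let $I\subset W$ be independent in $S\,\square\,T$, and let $e\in(A\times B)\setminus W$ have no neighbor in $I$. Then
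\[ \Pr[e\in\Ecr\mid\Ecr\cap W=I]=(1+O(n^{-1/4}))\lambda. \]
\end{lemma}

\begin{proof}
Delete $W$ and the neighbors of $I$ from $S\,\square\,T$. The remaining graph $\Gamma$ has $L=n^2/4-O(n^{5/4}\log n)$ vertices and maximum degree $\Delta\le2\log n$. Under the conditioning, $\Ecr\setminus I$ is a random independent set of $\Gamma$.

In the binomial model, the probability that a vertex of $\Gamma$ is chosen is $\lambda/(1+\lambda)$ times the probability that none of its neighbors is. It is therefore at most $\lambda$, and hence also at least $(1-\Delta\lambda)\lambda/(1+\lambda)$.

In $\mathcal T(n,m)$, the set is uniform among those of a given size $M=m-O(n^{5/4})$. If it contains a given vertex, we can replace that vertex in at least $L-(\Delta+1)M$ ways, and each outcome arises at most $M$ times. So each vertex is chosen with probability at most $\bar\lambda:=M/(L-(\Delta+1)M)$. If the set avoids $e$ and its neighbors, we can replace any of its $M$ elements by $e$, and each outcome arises at most $L$ times. So $e$ is chosen with probability at least $(1-(\Delta+1)\bar\lambda)M/L$. Both bounds are $(1+O(n^{-1/4}))\lambda$.
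\end{proof}

\section{Structural results}\label{sec:structure}

For fixed $\kappa\in\mathbb R$, let $N(\kappa):=\lfloor(1+\kappa\lambda^{1/3})/(2\lambda)\rfloor$. A defect edge is \emph{isolated} if it meets no other defect edge.

\begin{lemma}\label{lem:count}
If $\kappa>\mu$, then whp $S$ and $T$ are matchings with at most $N(\kappa)$ edges each. If $\kappa<\mu$, then whp each of them has at least $N(\kappa)$ isolated edges.
\end{lemma}

\begin{proof}
Let $\alpha(x)=\frac14x^2n^2e^{-x^2n/2}$. Then $\alpha(p_c)=1$ and $(\log\alpha)'(x)=2/x-xn$. Since $np_c^{2/3}\sim2^{1/3}n^{2/3}(\log n)^{1/3}$, equation~\eqref{eq:lambda} gives
\[ (\alpha(\lambda)-1)\lambda^{-1/3}\to\mu \]
when $\mu$ is finite. The same holds for $\mu=\pm\infty$, because $\alpha$ is decreasing for $x>\sqrt{2/n}$.

Condition on $A$, with $|A|=n/2+O(n^{1/3})$. Then $|S|$ is binomial with mean $(1+O(n^{-1/2}))\alpha(\lambda)/(2\lambda)$. As $\lambda^{-1/2}\ll\lambda^{-2/3}$, Chebyshev's inequality shows that whp $|S|\le N(\kappa)$ if $\kappa>\mu$, and whp $|S|\ge N(\kappa)$ if $\kappa<\mu$.

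The expected number of non-isolated edges is $O(nq_0\E|S|)$. If $\alpha(\lambda)\le2$, which is the case when $\kappa>\mu$, this is $O(1/\log n)$, so whp $S$ is a matching. If $\alpha(\lambda)>2$, then whp $(1-o(1))\E|S|\ge N(\kappa)$ edges are isolated. The same applies to $T$.
\end{proof}

The next lemma is a form of the reduction to `green-edge colorings' in~\cite[Section 3]{MPW}.

\begin{lemma}\label{lem:rigid}
Suppose $\mu>-\infty$. Then whp $\chi(\G)\ge3$, and if $\chi(\G)=3$, some independent set of $\G$ meets every defect edge.
\end{lemma}

\begin{proof}
Let $k=\lfloor1/(20\lambda)\rfloor$. By Lemma~\ref{lem:count} we may fix a typical $(A,B,S,T)$ and $6k$ isolated edges of $S$. Let $A_0$ be the set of their endpoints, and let $B_0$ be the set of isolated vertices of $\G[B]$.

Consider a triple $(v,X_1,X_2)$, where $v\in A$, the sets $X_1,X_2\subset A_0\setminus\{v\}$ are disjoint of size $k$, and $\{v\}\cup X_1\cup X_2$ spans no defect edge. Expose the pairs in $\{v\}\times B_0$ one at a time. Then take $\lceil\lambda n/10\rceil$ neighbors of $v$ in $B_0$, if they exist, and expose the pairs between them and $X_1\cup X_2$. We expose $O(n)$ pairs, no two adjacent in $S\,\square\,T$. By Lemma~\ref{lem:expose}, each is an edge with conditional probability at least $\lambda/2$.

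So the neighbors exist except with probability $e^{-\Omega(\lambda n)}$, and each is joined to both $X_1$ and $X_2$ with conditional probability at least $(1-e^{-k\lambda/2})^2=\Omega(1)$. Hence, except with probability $e^{-\Omega(\lambda n)}$, some vertex has a neighbor in each of $\{v\}$, $X_1$, $X_2$. There are at most $n3^{12k}=e^{o(\lambda n)}$ triples, so whp this holds for all of them.

In any proper $3$-coloring, $2k$ of our edges receive the same two colors, say red and green. Let $X_1$ be the red ends of $k$ of them and $X_2$ the green ends of the other $k$. If some $v\in A$ were blue, there would be a vertex with neighbors of all three colors. So whp every proper $3$-coloring uses only two colors on $A$, and likewise on $B$. These two pairs share a color, and its class meets every defect edge.

Finally, if $\G$ were $2$-colorable, giving an isolated vertex of $\G[A]$ a third color would put three colors on $A$.
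\end{proof}

\section{Reduction to 2-SAT}\label{sec:reduction}

Let $S'\subset S$ and $T'\subset T$ be sets of isolated edges. Regard each edge of $S'\cup T'$ as a variable whose two literals are its endpoints. Let $\varphi(S',T')$ contain the clause $\bar a\vee\bar b$ for each crossing edge $ab$ between such endpoints. Its satisfying assignments are exactly the independent sets of $\G$ made of one endpoint of each edge of $S'\cup T'$.

\begin{proposition}\label{prop:compare}
Fix $\kappa\in\mathbb R$ and a typical $(A,B,S,T)$. If $|S'|,|T'|\le N(\kappa)$, then $\Pr[\SAT(\varphi(S',T'))]\ge\Phi(\kappa)-o(1)$. If $|S'|=|T'|=N(\kappa)$, then this probability is $\Phi(\kappa)+o(1)$.
\end{proposition}

\begin{proof}
Write $N=N(\kappa)$, $\varphi=\varphi(S',T')$, and $\lambda_\pm=(1\pm n^{-1/5})\lambda$. Then $2N\lambda_\pm=1+(\kappa+o(1))(2N)^{-1/3}$. By Theorem~\ref{thm:SAT}, both formulas $F_\pm:=F^{(2)}_{N,\lambda_\pm}$ are satisfiable with probability $\Phi(\kappa)+o(1)$. Exposing the $O(n)$ possible clauses of $\varphi$ one at a time and using Lemma~\ref{lem:expose}, we obtain a coupling with $\varphi\subset F_+$. This proves the lower bound.

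Now let $|S'|=|T'|=N$, and expose the clauses one pair of variables at a time. By Lemma~\ref{lem:expose}, whatever the past, a pair carries a given clause and no other with probability at least $\lambda_-$. Let $\mathcal M$ be the set of pairs that carry two or more clauses of $F_-$, and let $F^\circ$ be $F_-$ with all clauses on these pairs removed. We can thus couple so that $F^\circ\subset\varphi$. It remains to show that whp $F_-$ is satisfiable if $F^\circ$ is.

We have $\E|\mathcal M|=O(1)$. By first moment bounds, whp the pairs in $\mathcal M$ are disjoint and carry exactly two clauses each. Condition on such an $\mathcal M$ and its clauses, and assign the variables of $\mathcal M$ so as to satisfy these clauses. The other pairs remain independent. Each carries at most one clause, and any given clause with probability at most $\lambda_-$.

Process each assigned variable $x$ once, as follows. Examine the pairs $\{x,y\}$ with $y$ unassigned. If one carries a clause whose $x$-literal is false, assign $y$ so as to satisfy it. This exploration is dominated by a branching process with offspring law $\mathrm{Bin}(N,2\lambda_-)$, which converges to $\mathrm{Poisson}(1)$. A critical Poisson branching process dies out almost surely, so the number of assigned variables is bounded in probability. Hence whp no unexamined pair of assigned variables outside $\mathcal M$ carries a clause. In that case the partial assignment satisfies every clause of $F_-$ that contains an assigned variable. All other clauses of $F_-$ lie in $F^\circ$, as required.
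\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:m} and~\ref{thm:p}]
Both defect graphs are forests whp, so $\chi(\G)\le4$ whp.

Let $\kappa>\mu$. By Lemma~\ref{lem:count} and Proposition~\ref{prop:compare}, with probability at least $\Phi(\kappa)-o(1)$ some independent set meets every defect edge. This set, the rest of $A$, and the rest of $B$ form a proper $3$-coloring.

Let $\kappa<\mu$. By Lemma~\ref{lem:count}, whp we can choose $S'$ and $T'$ of size $N(\kappa)$ before exposing $\Ecr$. By Lemma~\ref{lem:rigid} and Proposition~\ref{prop:compare}, $\Pr[\chi(\G)\le3]\le\Phi(\kappa)+o(1)$.

By Theorem~\ref{thm:Phi}, $\Phi$ extends continuously to $[-\infty,\infty]$ with $\Phi(-\infty)=1$ and $\Phi(\infty)=0$. Letting $\kappa\to\mu$ gives $\Pr[\chi(\G)\le3]\to\Phi(\mu)$. For constant $\omega$, Lemma~\ref{lem:rigid} also gives $\chi(\G)\ge3$ whp.
\end{proof}

\section{An exact formula for random \texorpdfstring{$2$}{2}-SAT}\label{sec:exact}

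From now on we reuse letters from Sections~\ref{sec:prelim}--\ref{sec:reduction} with new meanings. Let $\nu:=\tau N$ be the number of variables and let $w:=-\log(1-q)=q+O(q^2)$. We give each possible clause an independent $\mathrm{Poisson}(w)$ multiplicity, which does not change the probability of satisfiability.

\subsection{Cubes of solutions}
Let $\sigma$ be a solution of a $2$-SAT formula. Call a clause \emph{slack} if both its literals are true under $\sigma$. For every other clause, draw an arc from the variable of its true literal to the variable of its false literal. This gives a multidigraph $D_\sigma$.

Flipping a set $U$ of variables produces a solution if and only if no arc leaves $U$ and no slack clause lies inside $U$. Call $U$ \emph{free for $\sigma$} if this holds and every weak component of $D_\sigma[U]$ is strongly connected. Let $k_\sigma(U)$ be the number of these components.

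The next identity is a form of the known fact that the cube complex of a median graph has Euler characteristic $1$ (see~\cite{Skr}). We prove it directly.

\begin{lemma}\label{lem:euler}
For every $2$-SAT formula $F$,
\[ \mathbf 1_{\SAT(F)}=\sum_{\sigma\text{ a solution}}\ \sum_{U\text{ free for }\sigma}(-1/2)^{k_\sigma(U)}. \]
\end{lemma}

\begin{proof}
We may assume that $F$ has a solution $\sigma_0$. Let $\Delta_\sigma$ be the set where $\sigma$ and $\sigma_0$ differ. No arc of $D_\sigma$ leaves $\Delta_\sigma$, and no slack clause lies inside it.

Let $U$ be free for $\sigma$, and let $U'$ be one of its components. If a clause has exactly one variable in $U'$, then its other variable lies outside $U$ and has a true literal. So flipping $U'$ gives a solution, reverses the arcs inside $U'$, and leaves $U$ free with the same components. Such flips partition the pairs $(\sigma,U)$ into classes of size $2^{k_\sigma(U)}$.

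Each component is contained in $\Delta_\sigma$ or disjoint from it, so each class has exactly one member with $U\subset\Delta_\sigma$. The right side therefore equals
\[ \sum_\sigma\ \sum_{U\subset\Delta_\sigma\text{ free for }\sigma}(-1)^{k_\sigma(U)}. \]
The free subsets of $\Delta_\sigma$ are exactly the unions of sink strong components of $D_\sigma[\Delta_\sigma]$. A nonempty digraph has such a component. So the inner sum is $0$ if $\sigma\ne\sigma_0$, and it is $1$ if $\sigma=\sigma_0$.
\end{proof}

\subsection{Taking expectations}
For $\jj=(j_i)_{i\le\tau}\in\mathbb Z_{\ge0}^\tau$ write $j=\sum j_i$. Fix a vertex set with $j_i$ vertices in class $i$. Let $\mathcal D(\jj,r)$ be the set of multidigraphs on it with $j+r$ arcs and all in- and out-degrees positive. Loops are allowed if $\tau=1$, and every arc must join the two classes if $\tau=2$.

Let $\sg(D)=(-1/2)^k$ if $D$ has $k$ weak components and all are strongly connected, and let $\sg(D)=0$ otherwise. Put
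\[ a_{\jj,r}:=\frac1{\prod j_i!}\sum_{D\in\mathcal D(\jj,r)}\sg(D)\wt(D),\qquad \bar a_{\jj,r}:=\frac1{\prod j_i!}\sum_{D\in\mathcal D(\jj,r)}\wt(D). \]
Let $H_k(\theta):=e^{(N+k)\theta}(2-e^\theta)^{N-k}$. For real $h,s,\eta$ and $\theta=-h+is$, define
\[ \Psi_\jj:=\begin{cases}e^{w/8-\theta/2+\theta^2/(2w)}H_j(\theta)&\tau=1,\\ e^{(\theta^2-\eta^2)/w}H_{j_1}(\theta+\eta)H_{j_2}(\theta-\eta)&\tau=2.\end{cases} \]
Finally, with $(N)_k$ the falling factorial, let
\begin{equation}\label{eq:G}
\Pi_\jj:=\prod_i(N)_{j_i}(2w)^{j_i},\qquad G_\jj:=\Pi_\jj\Big(\frac\tau{2\pi w}\Big)^{\tau/2}\int_{\mathbb R^\tau}\Psi_\jj.
\end{equation}
The integral is over $s$ if $\tau=1$ and over $(s,\eta)$ if $\tau=2$. We set $G_\jj=0$ if some $j_i>N$.

\begin{proposition}\label{prop:exact}
The number $G_\jj$ does not depend on $h$, and
\[ \Pr[\SAT(F^{(\tau)}_{N,q})]=\sum_{r\ge0}P_r,\qquad P_r:=w^r\sum_\jj a_{\jj,r}G_\jj. \]
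\end{proposition}

\begin{proof}
If $\tau=1$, add an independent $\mathrm{Poisson}(w)$ number of loops to $D_\sigma$ at each variable. This changes neither the free sets nor their components.

Fix an assignment $\sigma$, a set $U$ with $k_i$ variables in class $i$, and a multidigraph $D$ on $U$ with $e(D)$ arcs. Consider the event that $\sigma$ is a solution, no arc leaves $U$, no slack clause lies inside $U$, and $D_\sigma[U]=D$. Of the four clauses on a pair, one is false, one is slack, and two are opposite arcs. So the event prescribes the values of
\[ \binom N2+k_1(N-k_1)+\binom{k_1}2+k_1^2=\binom{N+k_1}2 \]
Poisson variables if $\tau=1$, and of
\[ N^2+k_1(N-k_2)+k_2(N-k_1)+3k_1k_2=(N+k_1)(N+k_2) \]
if $\tau=2$. Calling this number $Q(\mathbf k)$, the event has probability $e^{-wQ(\mathbf k)}w^{e(D)}\wt(D)$.

Take expectations in Lemma~\ref{lem:euler}. Split $U$ into the vertices that meet no arc of $D$, say $l_i$ in class $i$, and the rest, say $j_i$ in class $i$. Summing over the $2^\nu$ assignments gives $\sum_{r,\jj}w^ra_{\jj,r}\Pi_\jj J_\jj$, where
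\[ J_\jj=\sum_{\mathbf l}e^{-wQ(\jj+\mathbf l)}\prod_i\binom{N-j_i}{l_i}2^{N-j_i-l_i}(-1)^{l_i}. \]
With $n_i=N+j_i+l_i$, and for any $h$,
\begin{align*}
e^{-w\binom{n_1}2}&=\frac1{\sqrt{2\pi w}}\int e^{w/8-\theta/2+\theta^2/(2w)+n_1\theta}\,ds,\\
e^{-wn_1n_2}&=\frac1{\pi w}\iint e^{(\theta^2-\eta^2)/w+n_1(\theta+\eta)+n_2(\theta-\eta)}\,ds\,d\eta.
\end{align*}
The binomial theorem now gives $\Pi_\jj J_\jj=G_\jj$.
\end{proof}

\subsection{Kernels}
A \emph{kernel of excess $r$} is a multidigraph $K$ on $[v]$ with $e=v+r$ arcs, loops allowed, in which all in- and out-degrees are positive and all total degrees are at least $3$. Thus $e\le3r$, with equality exactly when $K$ is cubic. The only kernel of excess $0$ is empty.

For a map $\phi:[v]\to[\tau]$, let $\jj(K,\phi)$ count the vertices of each class. If $\tau=2$, include in this count one extra vertex for each arc whose ends lie in the same class, placed in the other class.

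\begin{lemma}\label{lem:kernel}
Let $Y=\prod_{i\le\tau}z_i$. Summing over kernels of excess $r$,
\begin{equation}\label{eq:kernel}
\sum_\jj a_{\jj,r}\mathbf z^\jj=\sum_{K,\phi}\frac{\sg(K)\wt(K)}{v!}\,\mathbf z^{\jj(K,\phi)}(1-Y)^{1/2-e}.
\end{equation}
Moreover $|a_{\jj,r}|\le(8r/j)^{3/2}\bar a_{\jj,r}$ for $r,j\ge1$.
\end{lemma}

\begin{proof}
A member of $\mathcal D(\jj,r)$ is a disjoint union of directed cycles and a subdivided kernel. Directed cycles have exponential generating function $-\log(1-Y)$. With a factor $-1/2$ each, they contribute $(1-Y)^{1/2}$.

Subdividing an arc contributes $(1-Y)^{-1}$, times the variable of its extra vertex if it has one. The weights are consistent: $m$ parallel arcs are replaced by an unordered collection of paths, which accounts for the factor $1/m!$, and $m'$ arcs left undivided then retain the factor $1/m'!$. Subdivision preserves $\sg$. This proves~\eqref{eq:kernel}.

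The same formula holds for $\bar a_{\jj,r}$, with $\sg(K)$ replaced by $1$ and the exponent by $-1-e$. For $r\ge1$ we have $2\le e\le3r$, and
\[ 0<\frac{[Y^k](1-Y)^{1/2-e}}{[Y^k](1-Y)^{-1-e}}=\prod_{l=1}^k\Big(1-\frac{3/2}{e+l}\Big)\le\Big(\frac{e+1}{e+k+1}\Big)^{3/2}. \]
The corresponding monomial has degree $j\le v+e+2k\le2(e+k)$. Comparing the two formulas term by term gives the bound.
\end{proof}

\section{Asymptotics in the scaling window}\label{sec:window}

In this section $2Nw=1+\mu\nu^{-1/3}$ exactly, $N$ is large, and implicit constants may depend on the fixed number $\mu$. By symmetry we take $j_1\ge j_2$ in all estimates. If $\tau=1$ we set $j_2:=j_1$ and $\eta:=0$, while still $j=j_1$. Write
\[ d:=j_1-j_2,\qquad x:=j\nu^{-1/3},\qquad y:=\sqrt{j/(2\nu)}. \]
Note that $jy=x^{3/2}/\sqrt2$, and that $y\le1/\sqrt2$ when $j_1\le N$.

\subsection{The Gaussian integral}

\begin{lemma}\label{lem:modulus}
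There is a constant $C_0\ge|\mu|+2$ such that for $j_1\le N$ and $C_0\nu^{-1/3}\le h\le1$,
\[ |\Psi_\jj|\le\exp\big\{-2jh+jh^2+(\nu-j)h^3+O(\nu^{2/3}h^2)-\nu^{2/3}s^2-\beta\eta^2+2d|\eta|\big\}, \]
where $\beta:=1/w-\frac32(N-j_1)=\frac12(N+3j_1)+O(N^{2/3})$.
\end{lemma}

\begin{proof}
Let $a=1/(2e^h-1)$ and $b=a(1+a)$. Then $b\le2/(1+2h)\le2-h$. The function $\ell(h)=\log(2e^{-h}-e^{-2h})$ has $\ell'=a-1$, $\ell''=-b$, and $\ell'''=b(1+2a)\le6$. Hence $\ell(h)\le-h^2+h^3$, and
\begin{equation}\label{eq:centre}
e^{\tau h^2/(2w)}\prod_{i\le\tau}H_{j_i}(-h)\le\exp\{-2jh+jh^2+(\nu-j)h^3+O(\nu^{2/3}h^2)\}.
\end{equation}

Let $p(\eta)=|2-e^{\theta+\eta}|/(2-e^{-h})=|1+a-ae^{\eta+is}|$. Put $U=1-\cos s\le s^2/2$ and $V=\cosh\eta-1$. Then
\begin{equation}\label{eq:single}
e^{2\eta}p(-\eta)^2=((1+a)e^\eta-a)^2+2be^\eta U\le e^{4|\eta|}(1+2bU)\le e^{4|\eta|+bs^2}.
\end{equation}
Also $p(\eta)p(-\eta)=|Z-2bV|$, where $Z=e^{-is}(1+a-ae^{is})^2$ has $|Z|=1+2bU$ and $\Re Z=1-(1+2b)U$. As $b\le2$,
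\begin{align}
p(\eta)^2p(-\eta)^2&\le(1+2bU)^2+4b(1+2b)UV+4b^2V^2\notag\\
&\le e^{4bU}(1+5V+16V^2)\le e^{4bU}(1+V)^6\le e^{2bs^2+3\eta^2}.\label{eq:pair}
\end{align}
For $\tau=2$, \eqref{eq:single} and~\eqref{eq:pair} give
\[ \frac{|H_{j_1}(\theta+\eta)H_{j_2}(\theta-\eta)|}{H_{j_1}(-h)H_{j_2}(-h)}=\big(p(\eta)p(-\eta)\big)^{N-j_1}\big(e^\eta p(-\eta)\big)^d\le e^{Nbs^2+\frac32(N-j_1)\eta^2+2d|\eta|}. \]
For $\tau=1$, \eqref{eq:single} gives $|H_j(\theta)|\le H_j(-h)e^{Nbs^2/2}$. Multiply by the Gaussian factor and use~\eqref{eq:centre}. The coefficient of $-s^2$ is $\frac\tau2(1/w-Nb)\ge\nu h/2-O(\nu^{2/3})$, which is at least $\nu^{2/3}$ if $C_0$ is large.
\end{proof}

\begin{lemma}\label{lem:global}
For $j\ge1$,
\[ |G_\jj|\le\nu^{1/6}\exp\Big\{\frac{d^2}{2j_1}-j\Big(\frac54y+y^2\Big)+O(1+x)\Big\}. \]
\end{lemma}

\begin{proof}
We may assume $j_1\le N$. First,
\[ \Pi_\jj\le\exp\Big\{|\mu|x-\sum_{i\le\tau}\frac{j_i(j_i-1)}{2N}\Big\}\le\exp\{-jy^2+O(1+x)\}. \]
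Apply Lemma~\ref{lem:modulus} with $h=y+C_0\nu^{-1/3}$. Up to an error $O(1+x)$, the terms not involving $s$ or $\eta$ equal
\[ -2jy+jy^2+(\nu-j)y^3=jy\big(-\tfrac32+y-y^2\big)\le-\tfrac54jy. \]
Integrating the other terms, with the normalization in~\eqref{eq:G}, gives $O(\nu^{1/6}e^{d^2/\beta})$. Since $j_1\le N$, we have $d^2/\beta\le d^2/(2j_1)+O(d^2N^{-4/3})=d^2/(2j_1)+O(x)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\mathcal A(x):=\frac1{2\pi i}\int e^{u(t)-xt}\,dt$. For fixed $d_0$, uniformly over all $\jj$ with $d\le d_0$,
\[ G_\jj=\nu^{1/6}\sqrt{\pi/\tau}\,\mathcal A(x)+o(e^{-x}). \]
\end{lemma}

\begin{proof}
Take $h=C_0\nu^{-1/3}$. For $j_1\le N$, Lemma~\ref{lem:modulus} and $\Pi_\jj\le e^{|\mu|x}$ give
\[ \Pi_\jj|\Psi_\jj|=O\big(\exp\{-2x-\nu^{2/3}s^2-N\eta^2/4\}\big). \]
So $G_\jj=O(\nu^{1/6}e^{-2x})$. Integrating along $\Re t=|\mu|+2$ shows that $\mathcal A(x)=O(e^{-2x})$. This proves the claim for $x\ge\log\nu$.

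Let $x<\log\nu$. By the same bound, we may restrict the integral to $|s|\le\nu^{-1/3}\log\nu$ and $|\eta|\le\nu^{-1/2}\log\nu$. For small $\theta$,
\[ \log H_k(\theta)=2k\theta-(N-k)\big(\theta^2+\theta^3+O(|\theta|^4)\big). \]
Writing $\widetilde O$ to hide powers of $\log\nu$, we get on this region
\begin{align*}
\log(\Pi_\jj\Psi_\jj)&=\mu x+2j\theta-\mu\nu^{2/3}\theta^2-\nu\theta^3-4N\eta^2+\widetilde O(\nu^{-1/3})\\
&=u(t)-xt-4N\eta^2+\widetilde O(\nu^{-1/3}),
\end{align*}
where $t=-2\nu^{1/3}\theta-\mu$ lies on the line $\Re t=2C_0-\mu$.

Each variable of integration comes with a factor $(\tau/(2\pi w))^{1/2}=(1+O(\nu^{-1/3}))\sqrt{\nu/\pi}$. With this factor, the $s$-integral contributes $\nu^{1/6}\sqrt\pi\mathcal A(x)$, and for $\tau=2$ the $\eta$-integral contributes $2^{-1/2}$. The total error is $\widetilde O(\nu^{-1/6}e^{-2x})$.
\end{proof}

\subsection{Counting digraphs}
The gain from $d$ in the next lemma cancels the loss in Lemma~\ref{lem:global}.

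\begin{lemma}\label{lem:digraphs}
Let $j\ge1$, $0<zj_1\le9/16$, and $\bar y=\sqrt{zj/\tau}$. Then
\[ \sum_{r\ge0}z^r\bar a_{\jj,r}\le16\exp\Big\{j(\bar y+\bar y^2)-\frac{d^2}{2j_1}\Big\}. \]
Also $\bar a_{\jj,r}=0$ unless $j_2\ge1$ and $d\le r$.
\end{lemma}

\begin{proof}
If $\tau=2$, both classes must be nonempty and there are at least $j_1$ arcs in each direction. This gives the last claim.

Let $\Sur(l,k)$ be the number of surjections $[l]\to[k]$, and let
\[ B=\sum_l\frac{z^l}{l!}\Sur(l,j_1)\Sur(l,j_2). \]
A multiset of $l$ arcs has $l!$ times its weight many orderings. An ordered list of arcs is a list of tails together with a list of heads. Applying this to each direction separately when $\tau=2$, we obtain
\begin{equation}\label{eq:B}
\sum_rz^r\bar a_{\jj,r}=\Big(\frac{B^2}{z^{j_1+j_2}j_1!\,j_2!}\Big)^{\tau/2}.
\end{equation}

Let $0<\xi\le3/4$. The standard generating functions for surjections give
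\begin{align*}
\sum_l\Sur(l,k)\Big(\frac\xi k\Big)^l&=k!\Big(\frac\xi k\Big)^k\prod_{l=1}^k\frac1{1-l\xi/k}\le4\,k!\Big(\frac\xi k\Big)^ke^{k(\xi+\xi^2)/2},\\
\sum_l\Sur(l,k)\frac{\xi^l}{l!}&=(e^\xi-1)^k\le\xi^ke^{k(\xi+\xi^2)/2}.
\end{align*}
In the first line we bounded the last factor by $4$, and the others using
\[ -\int_0^1\log(1-\xi v)\,dv=\sum_{l\ge1}\frac{\xi^l}{l(l+1)}\le\frac{\xi+\xi^2}2. \]

Put $y_i=\sqrt{zj_i}$. Multiply the first series at $(k,\xi)=(j_1,y_1)$ by the second at $(j_2,y_1)$. The diagonal terms sum to $B$, so
\[ B\le4\,j_1!\,z^{j_1}y_1^{-d}\exp\{(j_1+j_2)(y_1+y_1^2)/2\}. \]
Multiply this by the bound with the two indices exchanged. Since $y_1^2+y_2^2=2\bar y^2$ and $y_1+y_2\le2\bar y$,
\[ \frac{B^2}{z^{j_1+j_2}j_1!\,j_2!}\le16\,(y_2/y_1)^d\exp\{(j_1+j_2)(\bar y+\bar y^2)\}. \]
Finally $(y_2/y_1)^d=(1-d/j_1)^{d/2}\le e^{-d^2/(2j_1)}$, and~\eqref{eq:B} gives the result.
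\end{proof}

\subsection{Summing over the excess}

\begin{proposition}\label{prop:dominate}
Uniformly in $r\ge1$ and large $N$, we have $|P_r|=O(r^{5/2}1.1^{-r})$.
\end{proposition}

\begin{proof}
Consider $\jj$ with $\bar a_{\jj,r}G_\jj\ne0$, so that $j\ge\tau$ and $j_1\le N$. Take
\[ z=\frac{1.05^2}{2N}\max\{1,x^{-3}\}. \]
Then $w/z\le\min\{1,x^3\}/1.1$.

If $x\ge1$, then $zj_1\le1.05^2/2<9/16$ and $\bar y=1.05y$. As $y\le1/\sqrt2$,
\[ j(\bar y+\bar y^2)-j\big(\tfrac54y+y^2\big)=jy(-0.2+0.1025y)\le-\frac{jy}{10}=-\frac{x^{3/2}}{10\sqrt2}. \]
If $x<1$, then $zj_1\le1.05^2\tau/(2j^2)<9/16$ and $j(\bar y+\bar y^2)=O(1)$. In both cases Lemmas~\ref{lem:global} and~\ref{lem:digraphs} give
\[ w^r\bar a_{\jj,r}|G_\jj|=O\big(\nu^{1/6}\,1.1^{-r}\min\{1,x^3\}\,e^{-x}\big). \]
By Lemma~\ref{lem:kernel} and $j^{3/2}=\nu^{1/2}x^{3/2}$, it follows that $w^r|a_{\jj,r}G_\jj|=O(r^{3/2}1.1^{-r}\nu^{-1/3}e^{-x})$. At most $r+1$ vectors $\jj$ contribute for each $j$, and $\sum_j\nu^{-1/3}e^{-x}=O(1)$.
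\end{proof}

\begin{proposition}\label{prop:termwise}
For each fixed $r\ge0$, we have $P_r\to\sqrt\pi\,c_r2^{-r}I_r(\mu)$.
\end{proposition}

\begin{proof}
Fix one of the finitely many pairs $(K,\phi)$ in~\eqref{eq:kernel}. Write $f=e(K)$, $\jj_0=\jj(K,\phi)$, and $\alpha_k=[Y^k](1-Y)^{1/2-f}$. Let $j_0$ be the sum of the entries of $\jj_0$. We have $\sum_k|\alpha_k|e^{-k\nu^{-1/3}}=O(\nu^{f/3})$; for $f=0$ this holds because $\sum|\alpha_k|=2$. So Lemma~\ref{lem:local} gives
\begin{align*}
\sum_{k\ge0}\alpha_kG_{\jj_0+(k,\dots,k)}&=\frac{\nu^{1/6}\sqrt{\pi/\tau}}{2\pi i}\int e^{u(t)-j_0t\nu^{-1/3}}\big(1-e^{-\tau t\nu^{-1/3}}\big)^{1/2-f}\,dt+o(\nu^{f/3})\\
&=\nu^{f/3}\Big(\frac{\tau^{-f}\sqrt\pi}{2\pi i}\int e^{u(t)}t^{1/2-f}\,dt+o(1)\Big).
\end{align*}
The second step is dominated convergence. On the line of integration $e^{u(t)}$ has Gaussian decay, and $\nu^{1/3}|1-e^{-\tau t\nu^{-1/3}}|$ lies between a positive constant and $\tau|t|$.

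Since $w^r\sim(\tau/(2\nu))^r$, only cubic kernels contribute to the limit. Each has $f=3r$ and $\tau^{2r}$ maps $\phi$, so the powers of $\tau$ cancel. It remains to note that, by~\eqref{eq:c} and the exponential formula,
\begin{equation}\label{eq:cubic}
c_r=\frac1{(2r)!}\sum_{K\text{ a cubic kernel on }[2r]}\sg(K)\wt(K).\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SAT}]
Suppose first that $2Nw=1+\mu\nu^{-1/3}$. By Propositions~\ref{prop:exact}, \ref{prop:dominate}, and~\ref{prop:termwise}, the probability of satisfiability tends to the right side of~\eqref{eq:series}. In Section~\ref{sec:Phi} we show that this series is continuous in $\mu$ and equals~\eqref{eq:airy}. The general case follows since the probability is monotone in $w$.
\end{proof}

\section{The limiting function}\label{sec:Phi}

We now prove Theorem~\ref{thm:Phi}. Until the end of the proof, $\Phi$ denotes the right side of~\eqref{eq:series}.

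\subsection{Convergence and tails}
A cubic kernel on $[2r]$ has $r$ vertices of out-degree $2$ and $r$ of in-degree $2$. Listing tails and heads in~\eqref{eq:cubic} gives
\begin{equation}\label{eq:cbound}
|c_r|2^{-r}\le\frac{2^{-r}}{(2r)!}\binom{2r}r\frac{(3r)!}{4^r}\le(27/8)^rr!.
\end{equation}
For $\mu$ in a compact subset of $\mathbb C$ and $T$ large, $\Re u(T+is)\le T^3/8+O(T^2)-Ts^2/4$. Integrating along $\Re t=(4r)^{1/3}$ shows that the $r$th term of~\eqref{eq:series} is $O((27/32)^r)$. So $\Phi$ is entire.

Let $\mu$ be real with $|\mu|$ large, and let $t_*=\max\{-\mu,\mu/3\}$. This is the positive zero of $u'(t)=(3t-\mu)(t+\mu)/8$. For $T\ge t_*$ we have
\[ |e^{u(T+is)}|=e^{u(T)-(3T+\mu)s^2/8}\le e^{u(T)-Ts^2/4}, \]
so $|I_r|\le e^{u(T)}T^{-3r}$ for $r\ge1$. Moreover
\[ u(T)-u(t_*)=\tfrac18(T-t_*)^2(T+2t_*+\mu)\le\tfrac18(T-t_*)^2(T+5t_*)\le0.16\,T^3. \]
Take $T^3=\max\{t_*^3,4r\}$ and use~\eqref{eq:cbound}. If $4r\le t_*^3$, then $|c_r2^{-r}I_r|\le e^{u(t_*)}(27/8)^rr!\,t_*^{-3r}$, and consecutive bounds have ratio at most $27/32$. If $4r>t_*^3$, the term is $O(e^{u(t_*)}(27/32)^r)$. Hence
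\[ \Phi(\mu)=\sqrt\pi\,(I_0-I_1/8)+O(e^{u(t_*)}\mu^{-6}). \]

We evaluate $I_0$ and $I_1$ by Laplace's method on $\Re t=t_*$. For $\mu\to+\infty$ we have $u(t_*+is)=-4\mu^3/27-\mu s^2/4-is^3/8$, so
\[ \Phi(\mu)=(1+O(\mu^{-3}))\,\frac{\sqrt\pi}{2\pi}\sqrt{\frac{4\pi}\mu}\sqrt{\frac\mu3}\;e^{-4\mu^3/27}=\Big(\frac1{\sqrt3}+O(\mu^{-3})\Big)e^{-4\mu^3/27}. \]
For $\mu\to-\infty$ we have $u(t_*+is)=-|\mu|s^2/4-is^3/8$. With $s$ a centered normal variable of variance $2/|\mu|$,
\[ \sqrt\pi I_0=\E\big[e^{-is^3/8}(1+is/|\mu|)^{1/2}\big]=1+\Big(\frac14+\frac34-\frac{15}{16}\Big)|\mu|^{-3}+O(\mu^{-6}). \]
Similarly $\sqrt\pi I_1=|\mu|^{-3}+O(\mu^{-6})$, which gives the stated left tail.

By Section~\ref{sec:window}, $\Phi$ is a limit of nonincreasing functions. It is analytic and nonconstant, so it is strictly decreasing.

\subsection{The Airy formula}
Define the entire function
\[ g(t):=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{e^{-tz}}{\Ai(z)}\,dz, \]
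which is real on the real axis. Up to scaling, it appears in the work of Groeneboom~\cite{Gro} and in the study of critical digraphs~\cite{DPRRW}. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:g}
Uniformly as $t\to\infty$ with $|\arg t|\le\pi/3$, there is an asymptotic expansion
\[ g(t)\sim2te^{-t^3/3}\Big(\sum_{r\ge0}c_r(-2t^3)^{-r}\Big)^2. \]
\end{lemma}

We first relate $g$ to $\Lambda$. In the integral for $g(e^{-i\pi/3}t)$ with $t>0$, rotate the two halves of the contour to $\arg z=-2\pi/3$ and $\arg z=\pi/3$. This is allowed because $1/\Ai$ decays superexponentially in the first sector swept, while in the second it is $O(|z|^{1/4})$ and the exponential decays. Substitute $z=e^{-2\pi i/3}x$ and use $\Ai(e^{-2\pi i/3}x)=\frac12e^{i\pi/6}(\Bi(x)-i\Ai(x))$ \cite[\S9.2]{DLMF}. By analytic continuation,
\begin{equation}\label{eq:gLambda}
\Lambda(t)=\tfrac12e^{i\pi/3}g(e^{-i\pi/3}t)\qquad(\Re t>0).
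\end{equation}

Use~\eqref{eq:gLambda} to extend $\Lambda$ to $\mathbb C$. Fix a large $R_0$. For $z=t^3$ with $|z|\ge R_0$ and $0\le\arg t\le2\pi/3$, Lemma~\ref{lem:g} allows us to define
\[ \varphi(z):=\big(\Lambda(t)e^{-t^3/3}/t\big)^{1/2}\sim\sum_{r\ge0}c_r(2z)^{-r}. \]
This function is analytic on $\{|z|>R_0\}$ slit along the positive axis. Its values on the two sides of the slit are complex conjugates, since $g$ is real on $\mathbb R$.

The jump across the slit is exponentially small. By the standard asymptotics \cite[\S9.7]{DLMF}, $\Ai/(\Ai^2+\Bi^2)$ is $O(x^{1/4}e^{-2x^{3/2}})$ as $x\to+\infty$ and $O(|x|^{1/4})$ as $x\to-\infty$. So for real $t\to\infty$,
\[ |\Im\Lambda(t)|=\frac1{2\pi}\Big|\int_{-\infty}^\infty\frac{e^{tx}\Ai(x)\,dx}{\Ai(x)^2+\Bi(x)^2}\Big|\le e^{(1/27+o(1))t^3}. \]
Since $\frac13-\frac1{27}>\frac14$, we get $\Im\varphi(z)=O(e^{-z/4})$ on the slit.

Apply Cauchy's formula to $\varphi-1$ on the slit domain. It gives
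\[ \varphi(z)=1+\int\frac{d\varrho(\zeta)}{z-\zeta}, \]
where $\varrho$ is a finite complex measure on $\{|\zeta|=R_0\}\cup[R_0,\infty)$, with density $O(e^{-\zeta/4})$ on the ray. Letting $z\to-\infty$ identifies its moments as $\int\zeta^{r-1}d\varrho=c_r2^{-r}$ for $r\ge1$.

Now let $z=(R+is)^3$ with $R$ large and $s>0$. This point is at distance at least $\min\{s,1\}$ from the support of $\varrho$. Using $|\zeta|^k\le5^kk!\,e^{|\zeta|/5}$, we obtain, uniformly in $k$,
\[ \Big|\varphi(z)-\sum_{r\le k}c_r(2z)^{-r}\Big|=\Big|z^{-k}\int\frac{\zeta^k\,d\varrho(\zeta)}{z-\zeta}\Big|=O\big(5^kk!\,R^{-3k}(1+s^{-1/2})\big). \]
Choose $k=\lfloor R^3/5\rfloor$, so that $5^kk!\,R^{-3k}=e^{-R^3/5+o(R^3)}$. Along $t=R+is$, the integral of $|e^{u(t)}t^{1/2}|(1+s^{-1/2})$ is at most $e^{R^3/8+o(R^3)}$. By conjugate symmetry, $\pi I_r=\Im\int_R^{R+i\infty}e^{u(t)}t^{1/2-3r}\,dt$. Therefore, as $R\to\infty$,
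\[ \frac1{\sqrt\pi}\Im\int_R^{R+i\infty}e^{u(t)}t^{1/2}\varphi(t^3)\,dt=\sqrt\pi\sum_{r\le k}c_r2^{-r}I_r(\mu)+o(1)\to\Phi(\mu). \]
Finally, $t^{1/2}\varphi(t^3)=e^{-t^3/6}\sqrt{\Lambda(t)}$ and $u(t)-t^3/6=-\mu^3/6+(\mu-t)^3/24$. So the left side is the expression in~\eqref{eq:airy}. This completes the proof of Theorem~\ref{thm:Phi}.\qed

\appendix

\section{Proof of Lemma~\ref{lem:g}}\label{app}

We first express the coefficients $c_r$ through a Gaussian expectation, and then show that the same expectation arises from $g$.

\subsection{A formal identity}
Expectations of formal power series in $\gamma$ are taken coefficientwise. Let $Z$ be a standard normal variable, and put
\[ E(y):=\sum_{r\ge0}\frac{(6r-1)!!}{36^r(2r)!}y^r,\qquad\rho:=(1-2i\gamma Z)^{1/2},\qquad\Sigma:=\frac{(1-\rho)^2(1+2\rho)}{6\gamma^2}+\frac{Z^2}2. \]
Then $E(\gamma^2)=\E e^{\gamma Z^3/6}$, and $\Sigma$ is a power series in $\gamma$ with no constant term. Define
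\begin{equation}\label{eq:Zq}
\mathcal Z_q:=\E\big[e^\Sigma\rho^{-q/2}E(q\gamma^2\rho^{-3})^q\big].
\end{equation}
Its coefficients are polynomials in $q$. We claim that
\begin{equation}\label{eq:Zminus}
\mathcal Z_{-1}=\Big(\sum_{r\ge0}c_r(-\gamma^2)^r\Big)^2.
\end{equation}

Let $q$ be a positive integer. Let $X_1,\dots,X_q$ be centered normal variables of variance $q$, independent of each other and of $Z$. The series $X_0=(1-\rho)/\gamma$ satisfies $X_0=iZ+\delta$, where $\delta=\gamma X_0^2/2$. One checks that $\Sigma=\gamma X_0^3/6-\delta^2/2$. Shifting $X_1$ by $\delta$ cancels the linear term in the exponent:
\[ \E_{X_1}e^{\gamma(X_1+iZ)^3/(6q)}=\E_{X_1}\exp\Big\{\frac1q\Big(\Sigma+\frac{(1-\rho)X_1^2}2+\frac{\gamma X_1^3}6\Big)\Big\}=e^{\Sigma/q}\rho^{-1/2}E(q\gamma^2\rho^{-3}). \]
Hence $\mathcal Z_q=\E\exp\{\frac\gamma{6q}\sum_a(X_a+iZ)^3\}$.

We have $\E(X_a+iZ)(X_b+iZ)=q\mathbf 1_{a=b}-1$. By Wick's formula, odd powers of $\gamma$ vanish and
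\[ [\gamma^{2r}]\mathcal Z_q=\frac1{(2r)!\,6^{2r}}\sum_H\ q^{-2r}\sum_{\sigma:[2r]\to[q]}\ \prod_{vv'\in H}\big(q\mathbf 1_{\sigma(v)=\sigma(v')}-1\big). \]
Here $H$ ranges over the pairings of $6r$ half-edges, three at each vertex of $[2r]$, viewed as multigraphs. Let $k(\cdot)$ count components and let $T_H$ be the Tutte polynomial. Expanding the product shows that the summand is the flow polynomial
\[ \sum_{A\subset H}(-1)^{3r-|A|}q^{|A|-2r+k(A)}=(-1)^{r+k(H)}T_H(0,1-q). \]

Both sides are polynomials in $q$, so we may set $q=-1$. By a theorem of Las Vergnas~\cite{LV}, $T_H(0,2)$ counts the orientations of $H$ in which every component is strongly connected. Each cubic multidigraph $K$ arises from $6^{2r}\wt(K)$ oriented pairings. The exponential formula therefore gives $\mathcal Z_{-1}=\exp\{-\sum_rs_r(-\gamma^2)^r\}$, which is~\eqref{eq:Zminus}.

\subsection{Laplace's method}
Uniformly as $v\to\infty$ with $\Re v\ge1$,
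\begin{equation}\label{eq:Ai}
\Ai(v^2)\sim\frac{e^{-2v^3/3}}{2\sqrt{\pi v}}\,E\Big(-\frac1{2v^3}\Big).
\end{equation}
For $|\arg v|\le5\pi/12$ this is the usual expansion \cite[\S9.7]{DLMF}. In the rest of the half-plane, the connection formula \cite[\S9.2]{DLMF} adds a term of relative size $O(|e^{4v^3/3}|)=e^{-\Omega(|v|^2)}$.

Let $|\arg t|\le\pi/3$ with $|t|$ large. In the definition of $g$, substitute $z=v^2$ and move the contour to $v=t+is$, $s\in\mathbb R$. No zero of $\Ai$ is crossed, and by~\eqref{eq:Ai} the integrand decays rapidly between the two contours. On the new line,
\[ \tfrac23v^3-tv^2=-\tfrac13t^3-ts^2-\tfrac23is^3. \]
Since $\Re t\ge|t|/2$, we may expand the remaining factors in $s$ and integrate term by term against $e^{-ts^2}$. This gives a uniform expansion $g(t)\sim2te^{-t^3/3}\sum_rg_rt^{-3r}$ with constant coefficients $g_r$.

To identify them, take $t>0$ and $\gamma=(2t^3)^{-1/2}$. Integrate instead along the vertical line $z=t^2(1-2i\gamma Z)=t^2\rho^2$, $Z\in\mathbb R$. There
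\[ \tfrac23z^{3/2}-tz=-\tfrac13t^3-\tfrac12Z^2+\Sigma,\qquad\frac1{2z^{3/2}}=\gamma^2\rho^{-3}, \]
and the real part of the first expression decreases in $|Z|$. Laplace's method and~\eqref{eq:Ai} give
\[ g(t)\sim2te^{-t^3/3}\,\E\big[e^\Sigma\rho^{1/2}/E(-\gamma^2\rho^{-3})\big]=2te^{-t^3/3}\mathcal Z_{-1}. \]
The lemma now follows from~\eqref{eq:Zminus}.\qed

\end{document}
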